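\documentclass[a4paper,12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\hol}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sI}{\mathcal{I}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\e}{\varepsilon}
\newcommand{\ra}{\rightarrow}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\mult}{mult}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{ex}[theo]{Example}

\begin{document}

\title[Matsusaka's big theorem]{Effective very ampleness and Matsusaka's big theorem (char $=p$)}
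\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Matsusaka's big theorem in positive characteristic, in every dimension: if $L$ is an ample line bundle on a smooth projective variety $X$ of dimension $n$, then $mL$ is very ample once $m$ exceeds an explicit function of $n$, $L^n$ and $K_X\cdot L^{n-1}$. The main step is to show that $2K_X+mL$ is very ample once $m$ exceeds an explicit function of $n$ alone. Neither bound depends on the characteristic. Hence smooth polarized varieties with given Hilbert polynomial form a bounded family over $\ZZ$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective variety of dimension $n$ over an algebraically closed field $k$, and let $L$ be an ample line bundle on $X$. A basic problem is to decide which multiples $mL$ are very ample. If $m$ can be chosen in terms of the Hilbert polynomial $\chi(X,tL)$ alone, then the pairs $(X,L)$ with that polynomial have a parameter space of finite type, and this is the first requirement for a theory of moduli.

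For curves the Riemann--Roch theorem gives the answer. For surfaces, in any characteristic, such a bound is due to Matsusaka and Mumford \cite{MM}.

\bigskip

If $\mathrm{char}(k)=0$ a bound exists in every dimension: this is Matsusaka's big theorem \cite{Ma}. Koll\'ar and Matsusaka \cite{KM} showed that only the numbers $L^n$ and $K_X\cdot L^{n-1}$ matter. Demailly \cite{De93} proved that $2K_X+12n^nL$ is always very ample, and Siu \cite{Si93} then made Matsusaka's theorem effective (see also \cite{De96}, \cite{Si96}). These proofs rest on vanishing theorems of Kodaira type, which fail if $\mathrm{char}(k)=p>0$.

In characteristic $p$, Koll\'ar \cite{Ko} proved Matsusaka's theorem for threefolds; to our knowledge the case $n\geq 4$ has remained open. Effective results are known for surfaces, by work of Ekedahl \cite{Ek}, Shepherd-Barron \cite{SB} and Di Cerbo and Fanelli \cite{DF}. In higher dimension they are known if $L$ is assumed to be globally generated (Smith \cite{Sm}, Keeler \cite{Ke}), or to have large Seshadri constants (Musta\c{t}\u{a} and Schwede \cite{MS}). On the other hand Fujita's conjecture is false: for every $p$ and every $m$, Gu, Zhang and Zhang \cite{GZZ} found a polarized surface on which $K_X+mL$ has a base point.

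\bigskip

Our aim is to prove the theorems of Matsusaka, Demailly and Siu in characteristic $p$, with larger constants. Set
$$c_n:=2^{n-1}(n+2),\qquad \ell_n:=(12\,n\,c_n)^n,\qquad m_n:=\ell_n+n+2 .$$
For $\mathrm{char}(k)=p>0$ we obtain the following results.

\begin{enumerate}
\item
If $A$ is ample, $A-K_X$ is nef, and $A^{\dim Z}\cdot Z>\ell_n$ for all subvarieties $Z\subset X$ of positive dimension, then $K_X+A$ is very ample (Theorem \ref{criterion}).
\item
$2K_X+mL$ is very ample for $m\geq m_n$. If $K_X$ is ample, then $mK_X$ is very ample for $m\geq \ell_n+2$ (Corollary \ref{adjoint}).
\item
$mL$ is very ample for $m\geq (n\Delta^2)^{3^{n-1}}$ (Theorem \ref{big}), where
$$\Delta:=L^n\cdot\Big(m_n+2\,\frac{K_X\cdot L^{n-1}}{L^n}\Big)^n .$$
\item
The smooth polarized varieties with given Hilbert polynomial, in all characteristics together, are fibres of one family of finite type over $\ZZ$. Outside a finite set of characteristics they all lift to the Witt vectors (Corollary \ref{bounded}).
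\end{enumerate}

By the examples of \cite{GZZ}, the coefficient $2$ in (2) cannot be replaced by $1$.

\bigskip

The new ingredient is Proposition \ref{sections}. It gives a lower bound for the number of sections of a suitable line bundle on an arbitrary curve $C\subset X$, however singular. These are sections on $C$ itself, and not on its normalization. Therefore vanishing to order $s$ at a point imposes on them no more conditions than it does on $X$, and this bounds the multiplicities of $C$. We get in this way a lower bound for Seshadri constants at every point, to which the criterion of \cite{MS} applies.

\subsection{Notation and preliminaries}
Except in Corollary \ref{bounded}, the ground field $k$ is algebraically closed of characteristic $p>0$. Varieties, subvarieties and curves are reduced and irreducible, and $X$ is a smooth projective variety of dimension $n\geq1$. Line bundles are written additively.

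We let $F$ be the absolute Frobenius morphism, and $q=p^e$. The functor $F^e_*$ is exact and does not change cohomology groups. For a coherent sheaf $\sF$ and a line bundle $B$ we have $(F^e_*\sF)(B)=F^e_*(\sF(qB))$. On a normal projective variety $Y$ there is the trace map
$$\Tr: F^e_*\omega_Y\ra\omega_Y ,\qquad \Tr(g^qu)=g\Tr(u)\ \text{ for } g\in\hol_Y ,$$
which is surjective over the smooth locus.

Let $H$ be ample and globally generated on a projective variety $Y$. A coherent sheaf $\sF$ is \emph{$0$-regular} if $H^j(Y,\sF(-jH))=0$ for all $j>0$. By Mumford's theorem \cite[Theorem 1.8.5]{La}, which holds in any characteristic, a $0$-regular sheaf is globally generated.

Mori's cone theorem \cite{Mo} also holds in any characteristic. It says that the closed cone of curves of $X$ is generated by its part where $K_X\geq 0$ and by curves $C$ with $0<-K_X\cdot C\leq n+1$. We use it in the form
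$$\text{(MORI)}\qquad A \text{ ample},\ \ A\cdot C\geq n+1 \text{ for all curves } C\ \Longrightarrow\ K_X+A \text{ is nef}.$$
In particular $K_X+(n+1)L$ is nef for every ample $L$.

Intersection numbers of nef classes with a subvariety are nonnegative. Hence they do not decrease when a nef class is added to one of the factors.

The Seshadri constant of an ample line bundle $B$ on $X$ is
$$\e(B):=\inf_{x\in C}\ \frac{B\cdot C}{\mult_xC},$$
the infimum being taken over all curves $C\subset X$ and all closed points $x\in C$. It is positive, since a multiple of $B$ is very ample. Clearly $\e(mB)=m\,\e(B)$, and $\e(B+N)\geq\e(B)$ for $N$ nef. If $\pi$ is the blow up of a point $x$, with exceptional divisor $E_x$, then $\pi^*B-tE_x$ is nef for $0\leq t\leq\e(B)$.

\section{Sections on singular curves in characteristic $p$}

In this section $H$ is an ample and globally generated line bundle, and we write $\sF(t)$ for $\sF(tH)$.

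\subsection{Quotients of regular sheaves}

A line bundle which receives a nonzero map from a globally generated sheaf has a section. If the sheaf is $0$-regular, one gets many sections.

\begin{lemma}\label{rank}
Let $Z$ be a projective variety of dimension $r$, let $\sF$ be a sheaf on $Z$ which is $0$-regular with respect to $H$, and let $\sF\ra N$ be a nonzero map to a line bundle. Then $h^0(Z,N)\geq H^r\cdot Z$.
\end{lemma}

\begin{proof}
The image $\sM\subset N$ has rank one. A general choice of $r+1$ sections of $H$ defines a finite morphism $\pi:Z\ra\PP^r$ of degree $H^r\cdot Z$. The sheaf $\pi_*\sF$ is $0$-regular on $\PP^r$, so it is globally generated, and so is its quotient $\pi_*\sM$. Hence
$$h^0(Z,N)\geq h^0(\PP^r,\pi_*\sM)\geq \mathrm{rank}(\pi_*\sM)=H^r\cdot Z. \qedhere$$
\end{proof}

\subsection{The main estimate}

Frobenius direct images are a source of regular sheaves; this is the method of Keeler \cite{Ke}, see also \cite{Sc}. To apply Lemma \ref{rank} we need a regular sheaf which lives on a subvariety $Z$ and maps to a line bundle on the same $Z$. We shall find it as a subquotient of $F^e_*\omega_X$. The search for $Z$ plays the role which the cutting down of log canonical centres has in \cite{AS}.

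\begin{prop}\label{sections}
Let $H$ be ample and globally generated on $X$, and let $C\subset X$ be a curve. Assume that $H-K_X$ has a section which does not vanish identically on $C$. Then there is a subvariety $Z$, with $C\subset Z\subset X$, such that
$$h^0(C,\hol_C(c_nH))\ \geq\ H^{\dim Z}\cdot Z .$$
\end{prop}

\begin{proof}
Let $\fp\subset\hol_X$ be the ideal of $C$, let $\eta$ be the generic point of $C$, and write $\omega=\omega_X$. The given section is a map
$$\sigma:\omega\ra\hol_X(1)$$
which is an isomorphism at $\eta$. For $i\geq0$ put
$$\alpha_i:=(2^i-1)(n+2),\qquad \gamma_i:=2^i(n+2).$$
Then $\gamma_i=\alpha_i+n+2$, $\ \alpha_{i+1}=\alpha_i+\gamma_i$ and $\gamma_{n-1}=c_n$.

We call a subvariety $Z\supset C$ \emph{$i$-rigid} if the restriction map
$$H^0(Z,\hol_Z(\gamma_i))\ra H^0(C,\hol_C(\gamma_i))$$
is injective. The curve $C$ itself is $i$-rigid for every $i$.

\bigskip

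{\bf Step I) We choose finitely many sheaves, and then a power of Frobenius.}

\medskip

We define finite sets $\sS_0,\dots,\sS_{n-1}$ of coherent sheaves on $X$. Each $\sG\in\sS_i$ will be a nonzero torsion free sheaf on a subvariety $Z_\sG$ of dimension at most $n-i$.

Let $\sS_0:=\{\omega\}$. Suppose that $\sS_i$ is defined, with $i\leq n-2$. Consider each $\sG\in\sS_i$ such that $Z_\sG$ contains $C$ and is not $i$-rigid. For it we choose a section
$$0\neq f_\sG\in H^0(Z_\sG,\hol_{Z_\sG}(\gamma_i)),\qquad f_\sG|_C=0 .$$
Multiplication by $f_\sG$ is an injective map $\sG(-\gamma_i)\ra\sG$. Its cokernel $\overline{\sG}$ has support of dimension at most $n-i-1$. We choose a finite filtration of $\overline{\sG}$ whose graded pieces are nonzero torsion free sheaves on subvarieties; every coherent sheaf has such a filtration \cite[Tag 01YF]{St}. Let $\sS_{i+1}$ be the set of all graded pieces obtained in this way.

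By Serre's vanishing theorem we can now fix $q=p^e$ such that
$$H^j(X,\sG(t))=0\quad\text{for all } j>0,\ \ t\geq q,\ \ \sG\in\sS_0\cup\dots\cup\sS_{n-1}.$$

We say that a coherent sheaf $\sF$ on $X$ \emph{has level $\alpha$} if
$$H^j(X,\sF(t))=0\quad\text{for all } j>0,\ \ t\geq(\alpha+1)q .$$
A sheaf of level $\alpha$ also has every larger level. Moreover:

\begin{itemize}
\item[(a)] an extension of two sheaves of level $\alpha$ has level $\alpha$;
\item[(b)] if $\sG$ lies in some $\sS_i$ and $b\leq\alpha q$, then $\sG(-b)$ has level $\alpha$;
\item[(c)] if $\sF$ has level $\alpha$, then $(F^e_*\sF)(\alpha+n+1)$ is $0$-regular.
\end{itemize}

The first two are clear. For (c), observe that for $1\leq j\leq n$
$$H^j\big(X,(F^e_*\sF)(\alpha+n+1-j)\big)=H^j\big(X,\sF((\alpha+n+1-j)q)\big)=0 .$$

\bigskip

{\bf Step II) We find a subquotient of $\omega$ which is detected by the trace along $C$ and has rigid support.}

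\medskip

For a coherent subsheaf $\sI\subset\omega$ put
$$T(\sI):=\Tr(F^e_*\sI)\subset\omega .$$
Since $\omega/\fp\omega$ is a line bundle on $C$, the inclusion $T(\sI)\subset\fp\omega$ can be tested at $\eta$, and it depends only on the stalk $\sI_\eta$. If it fails, then $T(\sI)_\eta=\omega_\eta$.

An \emph{$i$-pair} is a pair of coherent subsheaves $\sI'\subset\sI\subset\omega$ such that

\begin{itemize}
\item $\sI'$ has level $\alpha_i$;
\item $\sI/\sI'\cong\sG(-b)$, with $\sG\in\sS_i$ and $0\leq b\leq\alpha_iq$;
\item $T(\sI')\subset\fp\omega$ and $T(\sI)\not\subset\fp\omega$.
\end{itemize}

The last condition forces $\sI'_\eta\neq\sI_\eta$, so $Z_\sG\supset C$. As the trace is surjective, $0\subset\omega$ is a $0$-pair.

Suppose that we have an $i$-pair for which $Z_\sG$ is not $i$-rigid. Then $Z_\sG\neq C$, so $i\leq n-2$. We construct an $(i+1)$-pair.

Write $f=f_\sG$. For $0\leq j\leq q$, let $\sI_j\subset\sI$ be the inverse image of the subsheaf
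$$f^j\cdot\sG(-b-j\gamma_i)\ \subset\ \sG(-b).$$
Thus $\sI=\sI_0\supset\sI_1\supset\dots\supset\sI_q\supset\sI'$. Since $\sG$ is torsion free on $Z_\sG$,
$$\sI_q/\sI'\cong\sG(-b-q\gamma_i),\qquad \sI_j/\sI_{j+1}\cong\overline{\sG}(-b-j\gamma_i)\quad (0\leq j<q).$$
All the twists satisfy $b+j\gamma_i\leq\alpha_{i+1}q$. In particular $\sI_q$ has level $\alpha_{i+1}$, by (a) and (b).

Refine the chain from $\sI_0$ to $\sI_q$ by means of the chosen filtration of $\overline{\sG}$. The graded pieces of the refined chain have the form $\sG'(-b')$, with $\sG'\in\sS_{i+1}$ and $0\leq b'\leq\alpha_{i+1}q$. So, again by (a) and (b), all its members have level $\alpha_{i+1}$.

Trivialize $H$ at $\eta$, and lift $f$ to an element $g\in\hol_{X,\eta}$. Then $g\in\fp_\eta$, because $f$ vanishes on $C$. We have $(\sI_q)_\eta=g^q\sI_\eta+\sI'_\eta$, whence
$$T(\sI_q)_\eta=g\,T(\sI)_\eta+T(\sI')_\eta\subset(\fp\omega)_\eta .$$
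Therefore the trace of the last member of the chain lies in $\fp\omega$, while the trace of the first one does not. Two consecutive members then form an $(i+1)$-pair.

The process stops at the latest for $i=n-1$. We conclude that, for some $i\leq n-1$, there is an $i$-pair $\sI'\subset\sI$ such that $Z:=Z_\sG$ is $i$-rigid.

\bigskip

{\bf Step III) We count the sections on $Z$.}

\medskip

Consider the composite of the trace, of $\sigma$, and of the restriction to $Z$:
$$\phi:\ (F^e_*\sI)(\alpha_i+n+1)\ \ra\ \omega(\alpha_i+n+1)\ \ra\ \hol_X(\gamma_i)\ \ra\ \hol_Z(\gamma_i).$$
It is surjective at $\eta$, hence nonzero.

By (c), the subsheaf $(F^e_*\sI')(\alpha_i+n+1)$ is globally generated. Since $T(\sI')\subset\fp\omega$, the map $\phi$ sends its global sections to sections of $\hol_Z(\gamma_i)$ which vanish on $C$. These are zero, because $Z$ is $i$-rigid. So $\phi$ vanishes on this subsheaf, and induces a nonzero map
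$$\big(F^e_*(\sG(-b))\big)(\alpha_i+n+1)\ \ra\ \hol_Z(\gamma_i).$$
The source is a coherent $\hol_Z$-module, and it is $0$-regular by (b) and (c). Rigidity and Lemma \ref{rank} now give
$$h^0(C,\hol_C(\gamma_i))\ \geq\ h^0(Z,\hol_Z(\gamma_i))\ \geq\ H^{\dim Z}\cdot Z .$$
Finally $h^0(C,\hol_C(c_n))\geq h^0(C,\hol_C(\gamma_i))$, since $c_n\geq\gamma_i$ and $H$ is globally generated.
\end{proof}

\begin{ex}
The assumption on $H-K_X$ cannot be omitted. Let $X=C$ be a smooth plane curve of degree $d>10$, and let $H=\hol_C(1)$. Then $c_1=3$, and $h^0(C,\hol_C(3))=10<d$.
\end{ex}

\section{Inequalities for Seshadri constants}

We first recall how Seshadri constants control adjoint bundles. The next lemma is due to Musta\c{t}\u{a} and Schwede \cite{MS}; we include the short proof.

\begin{lemma}\label{ms}
Let $B$ be an ample line bundle on $X$.

(i) If $\e(B)>n$, then $K_X+B$ is globally generated.

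(ii) If $\e(B)>2n$, then $K_X+B$ is very ample.
\end{lemma}

\begin{proof}
We must show that
$$H^0(X,\omega_X(B))\ra H^0(X,\omega_X(B)\otimes\hol_X/\fa)$$
is surjective, where $\fa=\fm_x$ in case (i), and $\fa=\fm_x^2$ or $\fa=\fm_x\fm_y$ with $x\neq y$ in case (ii). Let $\pi:X'\ra X$ be the blow up of the point, or of the two points. In the three cases we set respectively
$$B':=\pi^*B-nE_x,\qquad \pi^*B-(n+1)E_x,\qquad \pi^*B-n(E_x+E_y).$$

The class $\pi^*B-tE_x$ is ample for small $t>0$ and nef for $t=\e(B)$. The class $\pi^*B-t(E_x+E_y)$ is ample for small $t>0$, and for $t=\e(B)/2$ it is the average of two nef classes. Hence $B'$ is ample in each case.

For large $q=p^e$, Serre's theorem gives $H^1(X',K_{X'}+qB')=0$. This means that $H^1(X,\fb\otimes\omega_X(qB))=0$, where respectively
$$\fb=\fm_x^{\,n(q-1)+1},\qquad \fm_x^{\,n(q-1)+q+1},\qquad (\fm_x\fm_y)^{n(q-1)+1}.$$
So every section of $\omega_X(qB)\otimes\hol_X/\fb$ extends to $X$.

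Looking at monomials in local coordinates, we see that $\fb$ is contained in the ideal generated by the $q$-th powers of the elements of $\fa$. Hence the trace induces a surjection of sheaves of finite length
$$F^e_*\big(\omega_X(qB)\otimes\hol_X/\fb\big)\ra\omega_X(B)\otimes\hol_X/\fa .$$
Given a section of the target, we lift it to the source, extend it to $X$, and take the trace of the extension.
\end{proof}

Lemma \ref{ms} produces, from an ample $A$, a globally generated bundle $H$ of size about $\big(n/\e(A)\big)A$. Proposition \ref{sections} then bounds the Seshadri constant of $H$ from below. The comparison of the two gives an inequality for $\e(A)$. The device of weighing sections on a subvariety against jets on $X$ appears in \cite{Si96} and \cite{De96}.

\begin{prop}\label{seshadri}
Let $A$ be an ample line bundle on $X$ such that $A+K_X$ and $A-K_X$ are nef. Let $s$ be a positive integer such that $A^{\dim Z}\cdot Z>s^n$ for all subvarieties $Z\subset X$ of positive dimension. Then
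$$n+5\,\e(A)\ \geq\ \frac{s}{c_n}.$$
\end{prop}

\begin{proof}
Put $\e:=\e(A)>0$ and $m:=\lfloor n/\e\rfloor+3$. Then
$$(m-1)\e>n,\qquad (m+2)\e\leq n+5\e .$$
Let $H:=2K_X+mA$.

The bundles $mA$ and $K_X+mA=(m-1)A+(A+K_X)$ are ample, and their Seshadri constants are larger than $n$. By Lemma \ref{ms}, both $H-K_X$ and $H$ are globally generated. Moreover
$$H-A=(m-3)A+2(A+K_X),\qquad (m+2)A-H=2(A-K_X)$$
are nef. In particular $H$ is ample, and $H^{\dim Z}\cdot Z>s^n$ for all $Z$ of positive dimension.

Let $C\subset X$ be a curve and $x\in C$ a closed point. By Proposition \ref{sections},
$$h^0(C,\hol_C(c_nH))\ >\ s^n\ \geq\ \dim_k\hol_{X,x}/\fm_x^s\ \geq\ \dim_k\hol_{C,x}/\fm_x^s\hol_{C,x}.$$
So $\hol_C(c_nH)$ has a nonzero section whose germ at $x$ lies in $\fm_x^s\hol_{C,x}$.

On the normalization of $C$ the ideal $\fm_x$ defines a divisor of degree $\mult_xC$, and our section vanishes on $s$ times this divisor. Hence
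$$s\cdot\mult_xC\ \leq\ c_n\,H\cdot C\ \leq\ c_n(m+2)\,A\cdot C .$$
Taking the infimum over $C$ and $x$, we get $s\leq c_n(m+2)\e\leq c_n(n+5\e)$.
\end{proof}

We can now prove our numerical criterion.

\begin{theo}\label{criterion}
Let $X$ be a smooth projective variety of dimension $n$ over an algebraically closed field of characteristic $p>0$. Let $A$ be an ample line bundle such that

\begin{itemize}
\item $A-K_X$ is nef, and
\item $A^{\dim Z}\cdot Z>\ell_n$ for all subvarieties $Z\subset X$ of positive dimension.
\end{itemize}

Then $\e(A)>2n$, and $K_X+A$ is very ample.
\end{theo}

\begin{proof}
Since $\ell_n\geq n+1$, the bundle $A+K_X$ is nef by (MORI). Proposition \ref{seshadri} with $s=12\,n\,c_n$ gives $5\,\e(A)\geq 11n$. We conclude by Lemma \ref{ms}.
\end{proof}

\begin{cor}\label{adjoint}
Let $X$ be as in Theorem \ref{criterion}, and let $L$ be an ample line bundle on $X$.

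(i) $2K_X+mL+N$ is very ample for all $m\geq m_n$ and all nef line bundles $N$.

(ii) If $K_X$ is ample, then $mK_X$ is very ample for all $m\geq\ell_n+2$.

(iii) If $-K_X$ is nef, then $mL$ is very ample for all $m\geq\ell_n+1$.
\end{cor}

\begin{proof}
For (i), apply Theorem \ref{criterion} to $A=K_X+mL+N$. Here $A-K_X$ is ample. By (MORI) the bundle $A-(m-n-1)L$ is nef, so $A$ is ample and
$$A^{\dim Z}\cdot Z\geq m-n-1>\ell_n .$$
For (ii) take $A=(m-1)K_X$, and for (iii) take $A=mL-K_X$.
\end{proof}

\begin{rem}
Item (iii) covers Fano varieties and varieties with numerically trivial canonical class. The constant $\ell_n$ grows like $2^{n^2+O(n\log n)}$, and we have not tried to optimize it.
\end{rem}

\section{Matsusaka's big theorem}

In this last section we remove the canonical class from Corollary \ref{adjoint}, (i).

\begin{theo}\label{big}
Let $X$ be a smooth projective variety of dimension $n$ over an algebraically closed field of characteristic $p>0$, and let $L$ be an ample line bundle on $X$. Set
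$$\Delta:=L^n\cdot\Big(m_n+2\,\frac{K_X\cdot L^{n-1}}{L^n}\Big)^n .$$
Then $mL$ is very ample for all $m\geq(n\Delta^2)^{3^{n-1}}$.
\end{theo}

We follow the induction on subvarieties of Siu \cite{Si93} and Demailly \cite{De96}. It requires an effective nonvanishing statement, which we obtain from the trace map.

\begin{lemma}\label{effective}
Let $Z$ be a projective variety of dimension $r\geq1$, with normalization $Z'$. Let $L$ be ample and $B$ very ample on $Z$, with $B-L$ nef, and put $d:=B^r\cdot Z$. Then for every integer $a\geq rd^2$ the pull back of $aL-B$ to $Z'$ has a nonzero section.
\end{lemma}

\begin{proof}
We denote line bundles on $Z$ and their pull backs to $Z'$ by the same letters.

\bigskip

{\bf Step I) The bundle $D:=aL-(d-1)B$ is big.}

\medskip

This is Siu's criterion \cite[Theorem 2.2.15]{La}, and its proof does not depend on the characteristic. Indeed, let $Y\in|B|$. Each $\hol_Y(-jB)$ with $j\geq0$ embeds in $\hol_Y$, so
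$$h^0(Z,tD)\ \geq\ h^0(Z,taL)-t(d-1)\,h^0(Y,taL).$$
For large $t$ the right hand side is a polynomial in $t$, in which $t^r$ has coefficient
$$\frac{a^{r-1}}{r!}\Big(a\,L^r\cdot Z-r(d-1)\,L^{r-1}\cdot B\cdot Z\Big).$$
This is positive, because $L^r\cdot Z\geq1$ and $L^{r-1}\cdot B\cdot Z\leq d$.

\bigskip

{\bf Step II) The sheaf $\omega_{Z'}(D+rB)$ has a nonzero section.}

\medskip

Choose $t$ such that $H^j(Z',\omega_{Z'}(t'B))=0$ for all $j>0$ and $t'\geq t$. Since $D$ is big, $qD-tB$ has a nonzero section for some $q=p^e$. Multiplying by it and taking the trace, we get a map
$$F^e_*\big(\omega_{Z'}(tB)\big)\ \ra\ F^e_*\big(\omega_{Z'}(qD)\big)\ \ra\ \omega_{Z'}(D)$$
which is surjective at the generic point. After twisting by $rB$, the source is $0$-regular with respect to $B$, hence globally generated. So the target, twisted by $rB$, has a nonzero section.

\bigskip

{\bf Step III) The sheaf $\omega_{Z'}$ embeds in $\hol_{Z'}((d-r-2)B)$.}

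\medskip

A general choice of $r+2$ sections of $B$ maps $Z$ finitely and birationally onto a hypersurface $V\subset\PP^{r+1}$ of degree $d$. Then $Z'$ is the normalization of $V$, and $\omega_V=\hol_V(d-r-2)$. By duality, $\omega_{Z'}$ is the conductor ideal times the pull back of $\omega_V$.

\bigskip

Steps II) and III) give a nonzero section of $D+(d-2)B=aL-B$ on $Z'$.
\end{proof}

\bigskip

\noindent{\em Proof of Theorem \ref{big}.}

Let $B:=2K_X+m_nL$. By Corollary \ref{adjoint}, $B+N$ is very ample for every nef $N$. It suffices therefore to show that $mL-B$ is nef.

By (MORI), $B-L$ is nef. The generalized Hodge inequality $B^n\,(L^n)^{n-1}\leq(B\cdot L^{n-1})^n$, which holds for ample classes in any characteristic (see \cite[Section 1.6]{La}), says that $B^n\leq\Delta$.

Fix a curve $C\subset X$. We construct subvarieties $X=Z_n\supset Z_{n-1}\supset\cdots$ containing $C$, with $\dim Z_r=r$, and we put
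$$d_r:=B^r\cdot Z_r,\qquad a_r:=n\,d_r^2 .$$
Suppose that $Z_r$ is given. By Lemma \ref{effective} there is a nonzero section $u$ of $a_rL-B$ on the normalization $Z_r'$. Choose a curve $C'\subset Z'_r$ which maps onto $C$.

If $u$ does not vanish identically on $C'$, then $(a_rL-B)\cdot C\geq0$, and we stop. This is always the case for $r=1$.

Otherwise $C'$ lies in a component of the divisor of $u$, and we let $Z_{r-1}$ be the image of this component in $X$. Then
$$d_{r-1}\ \leq\ (a_rL-B)\cdot B^{r-1}\cdot Z_r\ \leq\ a_rd_r\ =\ n\,d_r^3 ,$$
so that $a_{r-1}\leq a_r^3$.

Hence $(a_rL-B)\cdot C\geq 0$ for some $r\geq1$, where
$$a_r\ \leq\ a_n^{3^{n-r}}\ \leq\ (n\Delta^2)^{3^{n-1}}\ \leq\ m .$$
Thus $(mL-B)\cdot C\geq0$ for every curve $C$.
\qed

\bigskip

Since the bound does not involve $p$, we can treat all characteristics at once. By a \emph{smooth polarized variety} over a field we mean a smooth, projective, geometrically connected scheme together with an ample line bundle.

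\begin{cor}\label{bounded}
Fix $P\in\QQ[t]$, and consider the smooth polarized varieties $(X,L)$, over arbitrary fields, with $\chi(X,tL)=P(t)$.

(i) There is a smooth polarized family over a scheme $S$ of finite type over $\ZZ$ such that every such $(X,L)$, defined over a field $\kappa$, is the fibre over a $\kappa$-point of $S$.

(ii) Over each finite field there are only finitely many such $(X,L)$, up to isomorphism.

(iii) There is $p_0=p_0(P)$ such that, over every perfect field $\kappa$ of characteristic $p>p_0$, each such $(X,L)$ lifts to the Witt ring $W(\kappa)$.
\end{cor}

\begin{proof}
By Riemann--Roch, $P$ determines $n$, $L^n$ and $K_X\cdot L^{n-1}$. Very ampleness can be checked over the algebraic closure. So Theorem \ref{big}, together with Matsusaka's theorem \cite{Ma} in characteristic $0$, gives one integer $m$ such that $mL$ and $(m+1)L$ are very ample for all our pairs.

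A nondegenerate variety has degree larger than its codimension. Hence both bundles have at most $M:=(m+1)^nL^n+n$ independent sections. They embed $X$ in $\PP^M\times\PP^M$, in such a way that $L=\hol_X(-1,1)$ and the Hilbert polynomial with respect to $\hol(1,1)$ is $P((2m+1)t)$.

The corresponding Hilbert scheme is of finite type over $\ZZ$. Let $S$ be its open subscheme over which the fibres are smooth and geometrically connected, and $\hol(-1,1)$ is ample. This proves (i), and (ii) follows.

For (iii), write $S_\QQ$ as a finite union of smooth locally closed subschemes. For a suitable integer $p_0>0$ these extend to locally closed subschemes which are smooth over $\ZZ[1/p_0]$ and cover $S_{\ZZ[1/p_0]}$. If $p>p_0$, a $\kappa$-point of $S$ lies on one of them, and so lifts to $W(\kappa)$ by Hensel's lemma.
\end{proof}

\end{document}
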